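# Shrinking Ricci solitons with two conical ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete gradient shrinking Ricci solitons on $\mathbb R\times S^2\times S^3$ with two asymptotically conical ends. Thus a shrinker that is disconnected at infinity need not split off a line. The same construction gives infinitely many non-Einstein, non-Kähler shrinkers on $S^2\times S^4$, with unbounded diameter.

## 1. Introduction

A *shrinker* is a complete connected manifold $(M^n,g)$ with a function $f$ such that $\operatorname{Ric}+\nabla^2f=g/2$. An asymptotically conical end of a shrinker is determined by its cone [KW], and inherits structure from it, such as warped products with Einstein fibres [Ko]. These results concern one end at a time. A basic global question is how many ends a shrinker can have.

The only previously known shrinkers with more than one end are the products $\mathbb R\times N$. It has been open whether there are others, and in particular whether an asymptotically conical shrinker must be connected at infinity. The best previous results point towards rigidity.

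- Munteanu and Wang proved that a noncompact shrinker has one end if it is Kähler [MW1], or if $n\ge4$ and $\operatorname{scal}\le n/3$ [MW3].
- Ou and Wu [OW] proved that it has one end or splits if $|\operatorname{Ric}|^2\le(n-1)/4$. See He [He] for another criterion.
- Munteanu, Schulze and Wang [MSW] and Bertellotti and Buzano [BB] obtained bounds on the number of ends.

We show that this rigidity fails in general.

**Theorem A.** *For every sufficiently large even integer $k$ there is a shrinker $g_k$ on $\mathbb R\times S^2\times S^3$ both of whose ends are asymptotically conical. It contains a line but does not split off a line. The ratio $k^{-1}\max\operatorname{scal}(g_k)$ has a positive limit, so infinitely many of these shrinkers are distinct.*

Products with round spheres give two-ended shrinkers without a line factor in every dimension $n\ge8$. We do not settle dimensions $4$, $5$ and $7$.

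The first compact shrinker that is neither Einstein, Kähler, nor a product was found recently by Buttsworth and Wood [BW]. It is a single eight-dimensional example, obtained with computer assistance. Our method gives infinitely many on one six-manifold.

**Theorem B.** *For every sufficiently large even $k$ there is a shrinker on $S^2\times S^4$ that is non-Einstein, locally irreducible and nowhere locally Kähler. Its diameter is at least $c\sqrt k$, and its entropy tends to $-\infty$ as $k\to\infty$.*

**The idea.** Start with an asymptotically conical shrinker on $\mathbb R^3\times S^3$ of the type found by Angenent and Knopf [AK], and divide $S^3$ by $\mathbb Z_k$. Keep the part over a domain $\Omega\subset\mathbb R^3$, and close off the short Hopf circles along $\partial\Omega$ with Hamilton's cigar.

If the circles have length $2\pi\ell$, the cigar moves at the correct speed exactly when the outward normal derivative of $f$ is $2/\ell$. In the complex coordinate $z$ on a meridian plane of the asymptotic cone, a hyperbola $\operatorname{Re}z^2=\mathrm{const}$ solves this equation. If the meridian sector has angle greater than $\pi/2$, the hyperbola fits inside it, and $\Omega$ is an hourglass with two ends.

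Section 2 refines the matching argument of Böhm [Bö] and Angenent–Knopf to obtain this angle and a nondegeneracy property. The barrier in Section 5 is inspired by the Anderson–Chow estimate [AC].

**Conventions.** For a metric $g$ and a vector field $V$ put
$$E(g,V)=\operatorname{Ric}+\tfrac12\mathcal L_Vg-\tfrac12g,\qquad Lh=\Delta_Lh-\mathcal L_Vh+h,\qquad \mathfrak Bh=(\operatorname{div}h-\tfrac12d\operatorname{tr}h)^\sharp,$$
where $\Delta_L$ is the Lichnerowicz Laplacian. The standard variation formulas give
$$DE(h,Y)=-\tfrac12Lh+\tfrac12\mathcal L_{Y+\mathfrak Bh}\,g,\tag{1.1}$$
$$\langle Lh,h\rangle=\langle\Delta h-\nabla_Vh+2\operatorname{Rm}(h),h\rangle-2\langle E\circ h,h\rangle.\tag{1.2}$$
On a shrinker with $V=\nabla f$ we have $L=\Delta_f+2\operatorname{Rm}$. If there $Lh=0$ and $\operatorname{div}_fh=0$, then $(h,\frac12\operatorname{tr}h)$ solves the linearized shrinker equation. We write $O(\varepsilon^\infty)$ for a quantity that is $O(\varepsilon^N)$ for every $N$.

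## 2. A nondegenerate core

Let $X=\mathbb R^3\times S^3$. Let $\mathsf G=(O(2)\times O(1))\times\hat U$, where $\hat U\subset O(4)$ is generated by $U(2)$ and complex conjugation. "Invariant" means $\mathsf G$-invariant. Write $g_{S^3}=\sigma^2+\check g$, with $\sigma$ the Hopf connection form.

**Proposition 2.1.** *There is a shrinker $g_0=\gamma+b(s)^2g_{S^3}$ on $X$, with $\gamma=ds^2+a(s)^2g_{S^2}$ and potential $f(s)$, having the following properties.*

*(a) Near infinity there is a radial coordinate $R$ with $\nabla f=\frac12R\partial_R$. The functions $ds/dR$, $a/R$, $b/R$ are smooth functions of $R^{-2}$. Their values at $R=\infty$ are $1,A,B$, where $B>0$ and $\frac12<A<1$.*

*(b) A bounded invariant symmetric tensor with $Lh=0$ and $\operatorname{div}_fh=0$ vanishes.*

The auxiliary notation in the proof is local to this section.

### 2.1. The ODE

Consider $\operatorname{Ric}+\nabla^2f=\lambda g$. With $x=a'/a$, $y=b'/b$ and $\xi=2x+3y-f'$, it reads
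$$x'+\xi x=a^{-2}-\lambda,\qquad y'+\xi y=2b^{-2}-\lambda,\qquad \xi'=-2x^2-3y^2-\lambda.\tag{2.1}$$
Write $a=\frac12\psi e^{3v}$ and $b=2^{-1/2}\psi e^{-2v}$. Put
$$P=\psi',\qquad F=\psi f',\qquad Z=\lambda\psi^2,\qquad K(v)=\tfrac45(2e^{-6v}+3e^{4v})\ge4.$$
With a dot denoting $d/dt=\psi\,d/ds$, we obtain a five-dimensional system:
$$\begin{aligned}\ddot v&=(F-4P)\dot v-K'(v)/12,&\dot P&=K-4P^2+FP-Z,\\ \dot F&=PF+5\dot P+30\dot v^2+Z,&\dot Z&=2PZ.\end{aligned}\tag{2.2}$$
The equilibrium $\mathbf o=\{v=\dot v=F=Z=0,\ P=1\}$ is the Ricci-flat cone. The *Gaussian orbit* $v=0$, $P=1$, $F=Z>0$ is this cone with $f=\lambda s^2/2$. The eigenvalues at $\mathbf o$ are $2,2,-2\pm2i,-4$.

Put
$$J=\psi^2\Delta_ff=5\dot P+30\dot v^2+Z+(5P-F)F.$$
Since $\Delta_ff+2\lambda f$ is constant, $\dot J=2PJ-2ZF$. Let $u=(Z,J)$ and $\nu=\dot v+(2+2i)v$. The unstable manifold of $\mathbf o$ lies in $\{\nu=0\}$ and is a graph $P=P^u(u)$. Put $z=P-P^u(u)$. In the local coordinates $\mathbf x=(u,\nu,z)$,
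$$\dot u=2u+O(|\mathbf x||u|),\quad \dot\nu=(-2+2i)\nu+O(|\mathbf x||\nu|),\quad \dot z=-4z+O(|\mathbf x||z|+|\nu|^2).\tag{2.3}$$

### 2.2. Solutions smooth at the origin

Solutions that close smoothly at $s=0$, normalized by $b(0)=1$, are smoothly parametrized by $\lambda$ and $\kappa=f''(0)$; see [Bu, AK]. They fill a three-dimensional invariant manifold $\mathcal I$.

In the variables $(a',ay,a\xi,a^2/b^2,\lambda a^2)$, with time $ds/a$, the manifold $\mathcal I$ is an open part of the unstable manifold of the equilibrium $(1,0,2,0,0)$. The eigenvalues there are $2,2,2,-1,-1$. Hence linearized solutions that are smooth at $s=0$ are tangent to $\mathcal I$.

For $\lambda=\kappa=0$ the function $f$ is constant, and we obtain Böhm's Ricci-flat metric. Here (2.2) gives $\dot P=-6\dot v^2$ and $4P^2=K+6\dot v^2$. So the forward orbit is bounded, and it tends to $\mathbf o$ by LaSalle's principle.

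**Lemma 2.2.** *On Böhm's metric, $Q:=a^2(2b^{-2}-3y^2)\le18/29$.*

*Proof.* By (2.1), the functions $\hat x=ax$ and $\hat y=ay$ are positive, and $\hat x^2+6\hat x\hat y+3\hat y^2=1+3a^2/b^2$. Hence
$$Q=\tfrac23(\hat x^2-1)+4\hat x\hat y-\hat y^2,\qquad a\hat x'=1-\hat x^2-3\hat x\hat y,\qquad a\hat y'=Q-\hat x\hat y.$$
The function $D=1-\hat x-\frac34\hat y$ vanishes at $s=0$ and satisfies
$$aD'=-\big(\tfrac12(1+\hat x)+\tfrac38\hat y\big)D+\tfrac{15}{32}\hat y^2.$$
Thus $D\ge0$. Since $Q$ is increasing in $\hat x$, we get $Q\le3\hat y-\frac{29}8\hat y^2\le\frac{18}{29}$. ∎

### 2.3. Conical ends

Take $\lambda=\frac12$ and use the variables $T=1/Z$, $P$, $v$, $\mu=\dot P$, $\dot v$. Then $F=(Z+\mu+4P^2-K)/P$ and
$$\dot\mu=(F-2P)\mu+P(4P^2-K)+30P\dot v^2+K'\dot v.\tag{2.4}$$
After multiplication by $T$, the vector field is smooth at $T=0$. It has the equilibria $\{T=\mu=\dot v=0\}$, with eigenvalues $0,0,0,1/P,1/P$.

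A centre manifold is a graph $(\mu,\dot v)=O(T)$ over $(T,P,v)$. Since $\dot T=-2PT$, the pair $(P,v)$ solves a regular ODE in $T$ on it. So each $(P_\infty,v_\infty)$ near $(1,0)$ is the limit of an orbit. There are no stable directions, so this orbit eventually lies on every local $C^m$ centre manifold at its limit. It is therefore smooth in $T$ up to $T=0$.

These orbits fill a three-dimensional invariant manifold $\mathcal O$. The component of a linearized solution normal to $\mathcal O$ satisfies $\dot n=(Z/P+O(1))n$. Hence linearized solutions of polynomial growth in $s$ are tangent to $\mathcal O$.

Define $R$ by $d\log R/dt=Z/F=P+O(T)$ and $\psi/R\to P_\infty$. This gives the asymptotics in (a), with $A=\frac12P_\infty e^{3v_\infty}$.

Fix a small $\rho>0$, and use coordinates $(J,\nu,z)$ on the section $\{Z=\rho\}$. The Gaussian orbit meets it at $(J_*,0,0)$, where $J_*=6\rho-\rho^2$. Along this orbit the linearized $v$-equation decouples from the others. Varying $v_\infty$ and $P_\infty$ therefore gives tangent vectors $(0,e,0)$ and $(c_1,0,c_2)$ to $\mathcal O$, with $e\ne0$.

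We claim that $c_2\ne0$. By (2.4), the corresponding variation $\eta$ of $P$ satisfies
$$\ddot\eta=(Z-2)\dot\eta+8\eta,\qquad \eta(+\infty)=1.$$
If $c_2=0$, the variation is tangent to the unstable manifold of $\mathbf o$, so $\eta(-\infty)=0$. Then $\eta,\dot\eta>0$ at some time. These inequalities persist and force $\eta\to\infty$, a contradiction.

With $m=\operatorname{Re}(\nu/e)$, the section of $\mathcal O$ is thus locally given by
$$J=J_*+\Gamma_1(m,z),\qquad \operatorname{Im}(\nu/e)=\Gamma_2(m,z),\tag{2.5}$$
where $\Gamma_1(0)=0$ and $\Gamma_2$ vanishes to second order. On it,
$$v_\infty=m+O(|z|+m^2),\qquad P_\infty=1+O(|z|+m^2).\tag{2.6}$$

### 2.4. Matching

Choose a point $(0,\nu_0,z_0)$ of Böhm's orbit within distance $\rho$ of $\mathbf o$. We have $\nu_0\neq0$, because $\{\nu=0\}$ is invariant. On $\mathcal I$,
$$u=\psi^2\big(\lambda,\ 3\kappa-2\lambda(f-f(0))\big).$$
So $\mathcal I$ contains a graph over a neighbourhood of $u=0$ through the chosen point.

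For large $t_1$ and $|u_1|\le10\rho$, we seek the orbit that starts on this graph at $t=0$ and has $u(t_1)=u_1$. Put
$$\tilde u=e^{2(t_1-t)}u,\qquad \tilde\nu=e^{(2-2i)t}\nu,\qquad \tilde z=e^{3t}z.$$
By (2.3),
$$\dot{\tilde u}=O(|\mathbf x||\tilde u|),\qquad \dot{\tilde\nu}=O(|\mathbf x||\tilde\nu|),\qquad \dot{\tilde z}=-\tilde z+O(|\mathbf x||\tilde z|+e^{-t}|\tilde\nu|^2).$$
When these variables are at most $20\rho$, we have $\int_0^{t_1}|\mathbf x|\,dt\le C\rho$. Integrate the first equation from $t_1$ and the others from $0$. The resulting map is a contraction in the supremum norm, with constant $C\rho+o(1)$ as $t_1\to\infty$.

Its fixed point has bounded $u_1$-derivatives. Since the second equation has $\tilde\nu$ as a factor, we also get $\tilde\nu=\nu_0(1+O(\rho))$ and $|\partial_{u_1}\tilde\nu|\le C|\nu_0|$.

At fixed $u_1$, the $t_1$-derivative of the endpoint is $\dot{\mathbf x}-\partial_{u_1}\mathbf x\cdot\dot u$, and $|\dot u|\le C\rho$. So for $u_1=(\rho,J)$ the endpoint satisfies
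$$|\nu|\asymp e^{-2t_1},\quad \partial_{t_1}\log\nu=-2+2i+O(\rho),\quad \partial_J\nu=O(|\nu|),\quad |z|+|dz|=O(e^{-3t_1}).$$
The first equation in (2.5) determines $J=J(t_1)$, with $J'=O(e^{-2t_1})$. The second becomes
$$\sin\arg(\nu/e)=O(e^{-2t_1})\quad\text{in }C^1,\qquad\text{where }\ \frac d{dt_1}\arg\nu\ge1.$$
It has infinitely many simple zeros $t_1\to\infty$ with $m>0$.

These zeros give a sequence of shrinkers on $X$ along which $T\mathcal I\cap T\mathcal O$ is the flow direction. By (2.6), all but finitely many satisfy (a). The construction also shows how they converge:

- after rescaling to $b(0)=1$, they converge to Böhm's metric;
- where $b(0)\ll s\ll1$, their phase points tend to $\mathbf o$;
- on $s\ge s_0>0$, they converge to the Gaussian orbit, uniformly up to infinity in the variables of §2.3.

### 2.5. Nondegeneracy

We prove (b) for all sufficiently late members of this sequence. Let $h$ be as in (b). Its derivatives grow at most polynomially, by elliptic estimates. Invariance gives
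$$h=h_{\mathbb R^3}+h_1g_{S^3}+h_2b^2(3\sigma^2-g_{S^3}),$$
with coefficients defined on $\mathbb R^3$. The last summand decouples, and its equation is $\Delta_fh_2=8h_2/b^2$. Integration against $h_2e^{-f}$ gives $h_2=0$.

Decompose the rest under $O(3)$. Each component is built from a zonal harmonic $\mathsf Y$ on $S^2$ of even degree $l$. It suffices to write it as $\mathcal L_Wg_0$ on $\{s>0\}$, with $W$ bounded near $s=0$ and of polynomial growth. Indeed, $\operatorname{div}_fh=0$ then gives $\int|h|^2e^{-f}=0$.

**Degree $l=0$.** Remove the $ds^2$ component with a smooth radial vector field. What remains solves the linearization of (2.1), and is tangent to both $\mathcal I$ and $\mathcal O$. So it is a multiple of translation in $s$. The multiple is zero, because the variation of $a(0)$ vanishes.

**Degree $l\ge2$.** We use the Regge–Wheeler gauge. Let $2k_0\,ds\,d\mathsf Y$ and $a^2k_1\nabla^2_{S^2}\mathsf Y$ be the mixed and Hessian terms of $h$. They are removed by
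$$W=(k_0-\tfrac12a^2k_1')\,\mathsf Y\partial_s+\tfrac12k_1\nabla_{S^2}\mathsf Y,$$
which is $O(s)$ at the origin. The remaining variation has the form
$$\delta g=2\mathsf Y(n\,ds^2+\alpha a^2g_{S^2}+\beta b^2g_{S^3}),\qquad \delta f=\varphi\mathsf Y.$$
The functions $\beta(s)$ and $\varphi(s)$ tend to zero at the origin and grow at most polynomially.

On the base, the soliton equation is
$$\operatorname{Ric}_\gamma+\nabla^2(f-3\log b)-3(d\log b)^2=\gamma/2.$$
Linearizing its trace-free spherical part and its mixed part gives
$$n=\varphi-3\beta,\qquad(\alpha-n)'=(\xi-2x)n-3y\beta.\tag{2.7}$$
It follows that the variation of $\Delta_f$, applied to a radial function $w$, is $(-2n\Delta_\gamma w-6yw'\beta)\mathsf Y$. Now linearize $\Delta_f\log b=2b^{-2}-\frac12$ and $\Delta_ff+f=\mathrm{const}$. With $\mathcal D_l=\partial_s^2+\xi\partial_s-l(l+1)a^{-2}$, the result is
$$\mathcal D_l\beta+m_{11}\beta+m_{12}\varphi=0,\qquad \mathcal D_l\varphi+m_{21}\beta+m_{22}\varphi=0,\tag{2.8}$$
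where
$$\begin{aligned}m_{11}&=4b^{-2}-6y^2+6\Delta_\gamma\log b,&m_{12}&=-2\Delta_\gamma\log b,\\ m_{21}&=6\Delta_\gamma f-6yf',&m_{22}&=1-2\Delta_\gamma f.\end{aligned}$$

We claim that $\bar\beta=1$ and $\bar\varphi=\frac12+\frac{4s^2}{1+s^2}$ satisfy
$$\mathcal D_2\bar\beta+m_{11}\bar\beta+|m_{12}|\bar\varphi<0,\qquad \mathcal D_2\bar\varphi+|m_{21}|\bar\beta+m_{22}\bar\varphi<0\tag{2.9}$$
on all late members of the sequence. Otherwise, take points $s_j$ where (2.9) fails, and pass to a subsequence.

Suppose $s_j\to0$. The rescaled limit is Böhm's metric or its cone, where $f$ is constant and $a^2\Delta_\gamma\log b=Q$. After multiplication by $a^2$, the two expressions in (2.9) tend to $-6+8Q+|Q|$ and $-3$. The first is at most $-12/29$ by Lemma 2.2.

Suppose $s_j\ge s_0>0$. On the Gaussian cone,
$$a=\tfrac s2,\quad \xi=\tfrac5s-\tfrac s2,\quad m_{11}=\tfrac8{s^2},\quad m_{12}=-\tfrac2{s^2},\quad m_{21}=6,\quad m_{22}=-2.$$
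So $s^2$ times the first expression is $-16+2\bar\varphi\le-7$. The second is at most $-48/(1+s^2)-2\bar\varphi+6\le-3$. Both quantities converge uniformly on $[s_0,\infty)$. This proves the claim.

Add a small positive multiple of $e^{s^2/8}$ to both $\bar\beta$ and $\bar\varphi$. This preserves (2.9), since $\xi\sim-s/2$ and the $m_{ij}$ are bounded. Now $\max(|\beta|/\bar\beta,|\varphi|/\bar\varphi)$ tends to zero at $0$ and at $\infty$. A positive interior maximum would contradict (2.8) and (2.9).

Thus $\beta=\varphi=0$. By (2.7), $n=0$ and $\alpha'=0$. The spherical trace of the base equation then reads $(l(l+1)-2)\alpha=0$. This proves Proposition 2.1. ∎

Fix this shrinker. Put $V_0=\nabla f$, and extend $R$ to a smooth positive radial function on $X$.

## 3. The cigar

For $w\in\mathbb C$ put $r=\frac12\log(1+|w|^2)$ and $U=1-e^{-2r}$. The cigar
$$g_c=\frac{|dw|^2}{1+|w|^2}=\frac{dr^2}U+U(d\arg w)^2$$
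is a steady soliton with potential $-2r$ and vector field $-2U\partial_r$. Its Gauss curvature is $2e^{-2r}$. Its weighted Laplacian $\Delta_c$ acts on radial functions as $U\partial_r^2+2\partial_r$.

Let $L_0=\Delta_c+2\operatorname{Rm}$ act on rotation-invariant symmetric tensors on $\mathbb C\times\mathbb R^4$ that are independent of the $\mathbb R^4$ variables. Let $\mathcal S$ be the Fréchet space of such tensors, or vector fields, whose covariant derivatives of all orders $j\ge 0$ are $O(e^{-\delta r})$ for every $\delta<2$. Put
$$I(S)=\int_0^\infty\operatorname{tr}_cS\,dr,$$
where $\operatorname{tr}_c$ is the trace over $\mathbb C$. For $t=\operatorname{tr}_cH$ one computes
$$\operatorname{tr}_cL_0H=(\Delta_c+4e^{-2r})t=\big(U(t'+2t)\big)'.\tag{3.1}$$

**Lemma 3.1.** *(a) $L_0:\mathcal S\to\mathcal S\cap\ker I$ has a continuous right inverse that commutes with the symmetries.*

*(b) If $H(w,x)$, $x\in\mathbb R$, satisfies $(L_0+\partial_x^2)H=0$ and $|H|\le Ce^{-2r}$, then $H$ is a constant multiple of $e^{-2r}g_c$.*

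*Proof.* (a) On the components other than $\operatorname{tr}_c$, the operator $L_0$ is $\Delta_c$ or $\Delta_c-4e^{-2r}$. For $0<\delta<2$ we have $\Delta_ce^{-\delta r}\le-\delta(2-\delta)e^{-\delta r}$. The maximum principle and exhaustion therefore invert $L_0$ on these components. For the trace, take
$$t=e^{-2r}\int_0^r\frac{e^{2r'}}{U(r')}\Big(\int_0^{r'}\operatorname{tr}_cS\Big)dr'.$$
This has the required decay when $I(S)=0$.

(b) In $L^2(e^{2r}dr)$, the quadratic form of (3.1) is $-\int U(t'+2t)^2e^{2r}dr$. Hence $L_0\le0$, with null space spanned by $e^{-2r}g_c$. By interior estimates, the derivatives of $H$ are also $O(e^{-2r})$. So
$$\tfrac12\partial_x^2\|H\|^2=\|\partial_xH\|^2-\langle L_0H,H\rangle\ge0.$$
A bounded convex function is constant, so both terms on the right vanish. ∎

## 4. Approximate solitons

### 4.1. The hourglass

Put $\varepsilon=1/k$ and $\ell=\varepsilon b$. On $S^3/\mathbb Z_k$ the form $\sigma_k=k\sigma$ has period $2\pi$, and
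$$g_0=\gamma+\ell^2\sigma_k^2+b^2\check g.$$
Write $g_{S^2}=d\theta^2+\cos^2\theta\,d\vartheta^2$ and define
$$\tau=\frac4{B\varepsilon R^2},\qquad \Phi=\frac{\tau-\cos2A\theta}{2B},\qquad \omega=\arg(\tau+i\sin2A\theta).$$
The hyperbola is $\{\Phi=0\}$. We include its points at infinity, where $\tau=0$. It is then a compact arc on which $|\theta|\le\pi/(4A)$. **It avoids the poles $\theta=\pm\pi/2$ because $A>1/2$.**

Near this arc, $(\Phi,\omega)$ are smooth coordinates on $\{\tau\ge0\}$, with $\omega\in[-\frac\pi2,\frac\pi2]$. The ratio $\tau/\cos\omega$ is smooth and positive. On the arc, this ratio is $1$ and $\omega=2A\theta$.

Call a function *regular* if it is smooth in $(\varepsilon,\Phi,\omega)$, including at $\varepsilon=0$ and $\omega=\pm\pi/2$. Since $R^{-2}=B\varepsilon\tau/4$, Proposition 2.1(a) gives
$$V_0=-\frac\tau{2B}\partial_\Phi+\sin\omega\cos\omega\,\partial_\omega,\qquad \ell^2=\frac{\varepsilon b_1}{\cos\omega},\qquad b_1=4B+O(|\Phi|+\varepsilon),\tag{4.1}$$
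with $b_1$ regular. Put
$$e^3=\frac{d\omega}{2B\varepsilon\cos\omega},\qquad e^4=\frac{A\cos(\omega/2A)}{B\varepsilon}\,d\vartheta.$$
Then
$$G:=\ell^{-2}\gamma=(d\Phi/\varepsilon)^2+(e^3)^2+(e^4)^2+O(|\Phi|+\varepsilon),\tag{4.2}$$
with regular coefficients in this coframe. To check the leading term, note that $\zeta=\tau^{-1}e^{2iA\theta}$ is a conformal coordinate for $dR^2+A^2R^2d\theta^2$. The arc is $\operatorname{Re}\zeta=1$, and $\tan\omega=\operatorname{Im}\zeta$. We also record that at $\varepsilon=0$,
$$b^2|\nabla\Phi|^2=\tau^2+\sin^22A\theta=1+4B\Phi\cos\omega+O(\Phi^2).\tag{4.3}$$

For a small even function $p\in C^\infty[-\frac\pi2,\frac\pi2]$, put
$$r=(\Phi-p(\omega))/\varepsilon.$$
Let $\Omega\subset\mathbb R^3$ be the closed region that contains the origin and is bounded by $\{r=0\}$. Then $\Omega\cong\mathbb R\times D^2$.

Let $M$ be $\Omega\times S^3/\mathbb Z_k$ with the Hopf circles over $\partial\Omega$ collapsed. Near the collapsed set we use the fibre coordinate $w\in\mathbb C$ with $|w|^2=e^{2r}-1$. Thus $M$ is the product of $\mathbb R$ with the sphere bundle of $\mathbb R^2\oplus\mathcal O(k)\to S^2$. This rank-four bundle is trivial for even $k$, so
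$$M\cong\mathbb R\times S^2\times S^3.$$

### 4.2. The ansatz

Call $\{0\le r\le2\varepsilon^{-1/2}\}$ the *collar*, and use $(r,\omega)$ as coordinates there. Complete $e^3,e^4$ to a coframe by adding the covariant differential of $w$ and a local orthonormal coframe $e^5,e^6$ of $\varepsilon^{-2}\check g$. Taking components identifies invariant tensors with tensors on $\mathbb C\times\mathbb R^4$ that depend on $(w,\omega)$.

For invariant $H,Y\in C^\infty([-\frac\pi2,\frac\pi2],\mathcal S)$, set
$$\begin{aligned}g&=g_0+\ell^2\big((U^{-1}-1)dr^2+(U-1)\sigma_k^2+H\big),\\ V&=V_0+(U-1)V_0(r)\,\partial_r+\ell^{-2}Y.\end{aligned}\tag{4.4}$$
Put $V_\parallel=\sin\omega\cos\omega\,\partial_\omega$ and $q=\ell^2V_0(r)$. Then $g=\ell^2\hat g$ and $V=V_\parallel+\ell^{-2}\hat V$, where
$$\hat g=g_c+(G-dr^2)+(e^5)^2+(e^6)^2+H,\qquad \hat V=qU\partial_r+Y.$$
In particular, $g$ and $V$ are smooth at $w=0$. At $\varepsilon=0$ and $(p,H,Y)=0$, the pair $(\hat g,\hat V)$ is the steady soliton cigar $\times\,\mathbb R^4$.

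The following three facts govern all computations in the collar.

1. The vector dual to $e^3$ acts on components as $2B\varepsilon\cos\omega\,\partial_\omega$.
2. The structure functions of the coframe and the components of $d\log\ell$ are $O(\varepsilon)$, and depend smoothly on $(\varepsilon,\Phi,\omega)$.
3. The components of $(\mathcal L_{V_\parallel}-1)(\ell^2\hat h)$ are $\varepsilon(b_1\sin\omega\,\partial_\omega+c)\hat h$, with $c$ a regular matrix.

For the third, use (4.1). The functions $V_\parallel\log\ell^2-1$ and the coefficients of $\mathcal L_{V_\parallel}e^i$ are regular multiples of $\cos\omega$.

Consequently the components $\mathcal E$ of $E(g,V)$ are smooth expressions in $\varepsilon$, $\Phi=\varepsilon r+p$, $\omega$, and the jets of $(p,H,Y)$. At $\varepsilon=0$ they reduce to the steady expression $\operatorname{Ric}(\hat g)+\frac12\mathcal L_{\hat V}\hat g$ on $\mathbb C\times\mathbb R^4$, with $\omega$ frozen.

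**Proposition 4.1.** *There are $p,H,Y$, smooth in $\varepsilon$ and vanishing at $\varepsilon=0$, such that $\mathcal E$ and all its derivatives are $O(\varepsilon^\infty)$ on the collar.*

*Proof.* For $r\ge1$, the expression $\mathcal E$ vanishes if we set $U=1$ and $H=Y=0$, because $E(g_0,V_0)=0$. So each of its terms has a factor that decays like an element of $\mathcal S$.

For any smooth path $(p,H,Y)$ vanishing at $\varepsilon=0$, Taylor's theorem therefore gives an expansion $\mathcal E\sim\sum_{j\ge1}\varepsilon^j\mathcal E_j$, uniform on the collar, with $\mathcal S$-valued coefficients. The powers of $r$ that come from $\Phi=\varepsilon r+p$ are absorbed by the exponential decay.

Adding $\varepsilon^j(p_j,H_j,-\mathfrak BH_j)$ leaves the lower coefficients unchanged. It changes $\mathcal E_j$ by
$$\mathcal Tp_j-\tfrac12L_0H_j,$$
where $\mathcal T$ is the $p$-linearization of the steady expression.

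We compute $I(\mathcal Tp)$. The cigar trace is unaffected to first order by variations of coefficients of $G$ with an index $3$ or $4$. So only $G_{rr}$ and $q$ matter. For the surface $g_c+(G_{rr}-1)dr^2$ with vector field $qU\partial_r$, Gauss–Bonnet and the divergence theorem give
$$\frac1{2\pi}\int(\operatorname{scal}+\operatorname{div}\hat V)\,dA=2+q\sqrt{G_{rr}}.$$
The steady expression vanishes at $p=0$, so the variation of this integral is $I(\mathcal Tp)$. By (4.1)–(4.3), to first order,
$$q=-2-4Bp'\sin\omega,\qquad \sqrt{G_{rr}}=1-2Bp\cos\omega.$$
Hence
$$I(\mathcal Tp)=4B(p\cos\omega-p'\sin\omega).$$
This operator is onto the smooth even functions on $[-\frac\pi2,\frac\pi2]$. Indeed, $p\cos\omega-p'\sin\omega=\eta$ is solved by
$$p=\eta(0)\cos\omega-\sin\omega\int_0^\omega\frac{\eta(t)-\eta(0)}{\sin^2t}\,dt.$$

So we can choose $p_j$ with $I(\mathcal E_j+\mathcal Tp_j)=0$. Lemma 3.1(a) then provides $H_j$ making the $j$-th coefficient vanish. Induction and Borel's lemma complete the proof. ∎

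Cut off the difference between (4.4) and $(g_0,V_0)$ on $\varepsilon^{-1/2}\le r\le2\varepsilon^{-1/2}$, where it is $O(\varepsilon^\infty)$. This defines an invariant pair $(g,V)$ on $M$. In the collar, comparison with $g_0$ gives the estimate for curvature operators
$$\ell^2\operatorname{Rm}_g=\operatorname{Rm}_{g_c}+O(\varepsilon e^{-r}+\varepsilon^2).\tag{4.5}$$

Put $\varrho=\varepsilon R$ and $\tilde g=\varrho^{-2}g$. The metrics $\tilde g$ have bounded geometry, uniformly in $\varepsilon$. By (4.4), for every $j\ge0$,
$$\big|\tilde\nabla^j(V\log R-\tfrac12)\big|_{\tilde g}\le C_j\min(1,\varepsilon\varrho^{-2}).\tag{4.6}$$
Fix $\alpha\in(0,1)$ and define
$$\|h\|_2=\|\varrho^{-2}h\|_{C^{2,\alpha}(\tilde g)},\qquad \|S\|_0=\|S\|_{C^{0,\alpha}(\tilde g)}.$$
Then $\|E(g,V)\|_0=O(\varepsilon^\infty)$.

## 5. The linear problem

Let $\mathcal K$ be the space of bounded invariant solutions of $Lh=0$ on the core $X$. It is finite-dimensional, since $\Delta_f+2\operatorname{Rm}$ has discrete spectrum in $L^2(e^{-f})$. By Proposition 2.1(b), we can choose a space $\mathcal Z$ of compactly supported invariant vector fields for which
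$$\mathcal Z\times\mathcal K\to\mathbb R,\qquad(Z,h)\mapsto\int\langle\mathcal L_Zg_0,h\rangle e^{-f}\tag{5.1}$$
is a perfect pairing. For small $\varepsilon$ these fields descend to $M$. From now on $L$ is the operator of $(g,V)$.

**Proposition 5.1.** *There is $N$ with the following property. For small $\varepsilon$ and every invariant $S$ with $\|S\|_0<\infty$, there are an invariant $h$ and $Z\in\mathcal Z$ such that*
$$Lh-\mathcal L_Zg=S,\qquad \|h\|_2+|Z|\le\varepsilon^{-N}\|S\|_0.$$

A barrier will reduce the estimate to the core and to the waist of the hourglass. In the collar put $y=\omega/\sqrt\varepsilon$, and let
$$\mathcal W_D=\{r\le D,\ |y|\le D\}.$$

### 5.1. A barrier

Let
$$\mathcal P=\Delta-V+2\lambda_{\max}+2|E|,$$
where $\lambda_{\max}$ is the top eigenvalue of $\operatorname{Rm}$ on symmetric tensors. By (1.2) and Kato's inequality, $\mathcal P|h|\ge-|Lh|$ wherever $h\ne0$.

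**Lemma 5.2.** *There are constants $R_0,D,d$ and, for small $\varepsilon$, continuous functions $u$ on $M$ with $1\le u\le C\varepsilon^{-2-d}$ such that:*

- *$u$ is smooth and $\mathcal Pu\le-R^{-2}$ on $\{R>R_0\}\setminus\mathcal W_D$;*
- *$u\le2$ outside the collar;*
- *$\varepsilon^2u\le(1+y^2)^d(e^{-2r}+\varepsilon e^{-r})+2\varepsilon^2$ in the collar.*

*Proof.* Let $u_0=\max(1,2-R_0^2/R^2)$. On $X$, for $R>R_0$, we have $\mathcal Pu_0\le(C-R_0^2)R^{-2}$ with $C$ independent of $R_0$. Fix $R_0$ large. On $M$ it follows that
$$\mathcal Pu_0\le-2R^{-2}+C\ell^{-2}e^{-r},\tag{5.2}$$
where the last term is present only in the collar.

For a function $u(r,\omega)$, the facts in §4.2 give
$$\begin{aligned}\ell^2(\Delta-V)u={}&\Delta_cu-\varepsilon b_1\sin\omega\,u_\omega+O(\varepsilon^2)|u_{\omega\omega}|\\&+O(\varepsilon(1+r))\big(|\nabla u|+|\nabla^2u|+\varepsilon|u_\omega|+\varepsilon|\nabla u_\omega|\big).\end{aligned}$$
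Here $\nabla$ is the cigar derivative. By (4.5), the potential of $\ell^2\mathcal P$ is $4e^{-2r}+O(\varepsilon)$.

Put $m=(1+y^2)^d$ with $d\ge1$, and $\eta=e^{-2r}+\varepsilon e^{-r}$. Then
$$(\Delta_c+4e^{-2r})\eta=\varepsilon(-e^{-r}+3e^{-3r}),$$
and
$$|m_\omega|\le\frac{d\,m}{\sqrt\varepsilon},\qquad |m_{\omega\omega}|\le\frac{4d^2m}{\varepsilon(1+y^2)},\qquad \sin\omega\,m_\omega\ge\frac{d\,y^2m}{1+y^2}.$$
Use $C(1+r)e^{-2r}\le\frac14e^{-r}+C'e^{-2r}$. For $\varepsilon$ small depending on $d$, we obtain
$$\frac{\ell^2\mathcal P(m\eta)}{\varepsilon m}\le-\frac12e^{-r}+e^{-2r}\Big(C+\frac{Cd^2-c\,d\,y^2}{1+y^2}\Big),$$
with $c,C>0$ independent of $d$. Choose $d>2C/c$, and then $D$ large. Outside $\mathcal W_D$ the right side is at most $-\frac14e^{-r}$.

Take $u=u_0+\varepsilon^{-2}\chi m\eta$, where $\chi$ cuts off on $\varepsilon^{-1/2}\le r\le2\varepsilon^{-1/2}$. Where $\chi=1$, the term $-\frac14\varepsilon^{-1}\ell^{-2}e^{-r}$ dominates the error in (5.2). In the cutoff zone all errors are $O(\varepsilon^\infty)R^{-2}$. ∎

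### 5.2. The waist

**Lemma 5.3.** *Let $\mu\in\mathbb R$, and let $h_\varepsilon$ be a sequence of invariant tensors with $\varepsilon\to0$. Suppose that in the collar, on each bounded $y$-interval,*
$$|h_\varepsilon|\le C(e^{-2r}+\varepsilon e^{-r}+\varepsilon^2),\qquad |(L-\mu)h_\varepsilon|\le C\varepsilon.$$
*Then a subsequence of $H_\varepsilon=\ell^{-2}h_\varepsilon$ converges, locally uniformly in $(w,y)$, to $\varphi(y)e^{-2r}g_c$, where*
$$B\varphi''-y\varphi'+(1-\mu)\varphi=0.\tag{5.3}$$

*Proof.* By §4.2, the operator $H\mapsto L(\ell^2H)$ has order two in the cigar derivatives and in $\varepsilon\partial_\omega=\sqrt\varepsilon\,\partial_y$. Its coefficients differ by $O(\varepsilon(1+r))$ from those of
$$L_0+4B^2\cos^2\omega\,(\varepsilon\partial_\omega)^2-4B\sin\omega\,(\varepsilon\partial_\omega).$$
For bounded $y$, Taylor expansion turns it into
$$L_0+\varepsilon\big(L_1+4B^2\partial_y^2-4By\partial_y\big)+\varepsilon^{3/2}\mathcal R_\varepsilon.\tag{5.4}$$
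Here $L_1$ is an operator in $w$ alone, independent of $y$ and $\varepsilon$, and $\mathcal R_\varepsilon$ has order two in $(w,y)$. The coefficients of both, and their derivatives, are $O((1+r)^2)$. Also $\ell^2=4B\varepsilon+O(\varepsilon^2(1+r))$.

Let $\kappa(r)$ cut off between $|\log\varepsilon|$ and $|\log\varepsilon|+1$, and put $\varphi_\varepsilon=I(\kappa H_\varepsilon)$. On the cutoff interval $|H_\varepsilon|=O(\varepsilon^2)$. So (3.1) and integration by parts give $I(\kappa L_0H_\varepsilon)=O(\varepsilon^2)$.

Apply $\varepsilon^{-1}I(\kappa\,\cdot)$ to the equation and move all $w$-derivatives off $H_\varepsilon$. This gives
$$4B^2\varphi_\varepsilon''-4By\varphi_\varepsilon'-4B\mu\varphi_\varepsilon+I(\kappa L_1H_\varepsilon)=\eta_0+\eta_1'+\eta_2'',\tag{5.5}$$
where $\eta_i\to0$ locally uniformly. Both $\varphi_\varepsilon$ and $I(\kappa L_1H_\varepsilon)$ are locally bounded. Hence $4B^2\varphi_\varepsilon-\eta_2$ is locally uniformly Lipschitz. So a subsequence of $\varphi_\varepsilon$ converges locally uniformly to some $\varphi$.

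Given $y_\varepsilon\to y_0$, put $x=(y-y_\varepsilon)/(2B\sqrt\varepsilon)$. By (5.4) and elliptic estimates, $H_\varepsilon$ subconverges in $C^1_{\rm loc}$, as a function of $(w,x)$, to a tensor as in Lemma 3.1(b). The limit is a multiple of $e^{-2r}g_c$. Since $I(e^{-2r}g_c)=1$, the assumed decay shows that the multiple is $\varphi(y_0)$. This proves the asserted convergence.

Passing to the limit in (5.5) gives
$$B\varphi''-y\varphi'+(\mu_0-\mu)\varphi=0,\qquad 4B\mu_0:=I\big(L_1(e^{-2r}g_c)\big).$$
The constant $\mu_0$ is independent of the sequence, so one example determines it.

Diffeomorphism invariance, scaling and (1.1) give the identity
$$L\operatorname{Ric}-\operatorname{Ric}=\mathcal L_VE-E-2DE(E,0).$$
Its right side is $O(\varepsilon^\infty)$. By (4.5), the sequence $h_\varepsilon=\varepsilon\operatorname{Ric}$ satisfies the hypotheses with $\mu=1$, and its limit $\varphi$ is a nonzero constant. Therefore $\mu_0=1$. ∎

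### 5.3. A Schauder estimate

**Lemma 5.4.** *If $h$ is bounded, then $\|h\|_2\le C(\sup|h|+\|Lh\|_0)$, with $C$ independent of $\varepsilon$.*

*Proof.* By (4.6), the tensor $\tilde h=\varrho^{-2}h$ satisfies
$$\Delta_{\tilde g}\tilde h-\varrho^2\mathcal L_V\tilde h+(\text{lower-order terms})=Lh.$$
The lower-order coefficients are bounded in every $C^j(\tilde g)$.

Fix a point, at which $\varrho=\varrho_0$, say. Let $\Psi_s$ be the flow of $-V$ for $0\le s\le\log(1+\varrho_0^2)$. By (4.6), along its orbits
$$\frac{d}{ds}\varrho^2=-\varrho^2+O(\min(\varrho^2,1)).$$
For orbits starting in the unit $\tilde g$-ball about the point, this gives $e^s\varrho^2\asymp\varrho_0^2$. Hence $\int\varrho^{-2}ds\le C$.

The tensor
$$\mathcal L_V\tilde g=2\varrho^{-2}(E-\operatorname{Ric})+(1-2V\log R)\tilde g$$
is $O(\varrho^{-2})$ in every $C^j(\tilde g)$. By Gronwall's inequality, the metrics $\Psi_s^*\tilde g$ are uniformly equivalent to $\tilde g$ on the ball, and are bounded there in every $C^j$.

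Put $t=(1-e^s)/\varrho_0^2\in[-1,0]$. After pulling back by $\Psi_s$, the term $-\varrho^2\mathcal L_V$ becomes $-e^s\varrho^2\varrho_0^{-2}\partial_t$. So $\Psi_s^*\tilde h$ solves a uniformly parabolic system with scalar principal part.

The interior estimate of Brandt and Knerr [Br, Kn] bounds the spatial $C^{2,\alpha}$ norm of a solution by its supremum and the supremum in time of the spatial $C^{0,\alpha}$ norm of the source. Apply it at $t=0$, absorbing the lower-order coupling by interpolation. ∎

### 5.4. Proof of Proposition 5.1

For $R_*\ge\varepsilon^{-1}$, the domain $\{R\le R_*\}$ is compact, and its boundary is smooth by (4.6). On it consider the problem
$$Lh-\mathcal L_Zg=S,\qquad h|_{R=R_*}=0,\qquad \int\langle h,\mathcal L_{Z'}g\rangle e^{-f}=0\quad\text{for all }Z'\in\mathcal Z.\tag{5.6}$$
This is a Fredholm problem of index zero for invariant $(h,Z)$. We claim that for small $\varepsilon$, uniformly in $R_*$,
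$$\sup\frac{|h|}u+|Z|\le C\sup R^2|S|.\tag{5.7}$$
Otherwise there is a sequence with $\varepsilon\to0$, left side equal to $1$, and $\sup R^2|S|\to0$. We examine three regions.

*The core.* Lift to $X$. A subsequence converges locally to a bounded $h_\infty$ with $Lh_\infty=\mathcal L_{Z_\infty}g_0$. Pairing with $\mathcal K$ and using (5.1) gives $Z_\infty=0$. So $h_\infty\in\mathcal K$, and the orthogonality condition gives $h_\infty=0$. Thus $Z\to0$, and $h\to0$ on $\{R\le R_0\}$.

*The waist.* By Lemma 5.2, we can apply Lemma 5.3 to $\varepsilon^2h$ with $\mu=0$. The limit $\varphi$ is even and grows at most polynomially. Differentiating (5.3) gives $B\varphi'''=y\varphi''$, so $\varphi''$ is a multiple of $e^{y^2/2B}$ and must vanish. Then (5.3) makes $\varphi$ a multiple of $y$. Evenness gives $\varphi=0$. Since $\varepsilon^2u\ge e^{-2D}$ on $\mathcal W_D$, we get $|h|/u\to0$ there.

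*The remaining region.* The maximum of $|h|/u$ therefore tends to $1$, and is attained at an interior point of $\{R>R_0\}\setminus\mathcal W_D$. At that point,
$$-|S|\le\mathcal P|h|\le\frac{|h|}u\,\mathcal Pu\le-\tfrac12R^{-2}.$$
This contradicts $\sup R^2|S|\to0$, and proves (5.7).

Hence (5.6) is solvable. Let $R_*\to\infty$ and take a locally convergent subsequence. The bounds $u\le C\varepsilon^{-2-d}$ and $R^2|S|\le\varepsilon^{-2}\|S\|_0$, together with Lemma 5.4, finish the proof. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

For $x=(h,Z)$ put $\|x\|=\|h\|_2+|Z|$. Following DeTurck, we use the vector field $V+Z-\mathfrak Bh$. By (1.1),
$$E(g+h,\,V+Z-\mathfrak Bh)=E(g,V)-\tfrac12(Lh-\mathcal L_Zg)+\mathcal Q(x),\tag{6.1}$$
where
$$\mathcal Q(x)=\operatorname{Ric}(g+h)-\operatorname{Ric}(g)-D\operatorname{Ric}(h)+\tfrac12\mathcal L_{Z-\mathfrak Bh}\,h.$$
The unbounded field $V$ does not occur in $\mathcal Q$. After increasing $N$, we therefore have, for small $x,x'$,
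$$\|\mathcal Q(x)-\mathcal Q(x')\|_0\le\varepsilon^{-N}(\|x\|+\|x'\|)\|x-x'\|.$$

Put $x_0=0$. Let $x_1$ be given by Proposition 5.1 with source $2E(g,V)$. Inductively, let $x_{j+1}-x_j$ be given by it with source $2\mathcal Q(x_j)-2\mathcal Q(x_{j-1})$. Since $\|E(g,V)\|_0=O(\varepsilon^\infty)$, the sequence converges geometrically for small $\varepsilon$. Its limit has norm $O(\varepsilon^\infty)$ and makes (6.1) vanish.

For small $h$ the equation is elliptic, so $h$ is smooth. Thus $g_k=g+h$ is a complete shrinking Ricci soliton with
$$|\operatorname{Rm}|\le C(\varepsilon R)^{-2}.$$
By Naber [Na], a complete shrinking soliton of bounded curvature admits a gradient shrinker structure. By Munteanu and Wang [MW2], a shrinker whose Ricci curvature tends to zero at infinity is asymptotically conical along each end.

The manifold $M\cong\mathbb R\times S^2\times S^3$ has two ends, so it contains a line. It does not split off a line, because its curvature is not identically zero and tends to zero at infinity. Finally, (4.1) and (4.5) give $\max\operatorname{scal}(g_k)=(1+o(1))k/B$. ∎

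### Proof of Theorem B

Repeat Sections 4 and 5 with the group $O(3)\times\hat U$ and with
$$\Phi=\frac{\tau-1}{2B}.$$
Now $\Omega$ is a ball, and $M$ is the sphere bundle of $\mathbb R^3\oplus\mathcal O(k)\to S^2$. For even $k$ this is $S^2\times S^4$.

There is no variable $\omega$. The function $p$ is a constant, $V_\parallel=0$, and $\ell^2=\varepsilon b_1$. We take $e^3,e^4$ orthonormal for $(A/B\varepsilon)^2g_{S^2}$. The proof simplifies in three places.

- In Proposition 4.1, at $\varepsilon=0$ we have $q=-2$ and $G_{rr}=\tau^{-2}$. So $I(\mathcal Tp)=4Bp$, which is invertible.
- In Lemma 5.2 we take $m=1$ and $\mathcal W_D=\{r\le D\}$.
- In Lemma 5.3 the limit $\varphi$ is a number satisfying $(\mu_0-\mu)\varphi=0$. The Ricci tensor again gives $\mu_0=1$. So $\varphi=0$ when $\mu=0$.

The same iteration gives a shrinker on $S^2\times S^4$. On it $R$ ranges from $O(1)$ to a multiple of $\sqrt k$, and $|\nabla R|\le C$. Hence the diameter is at least $c\sqrt k$. A unit ball in the core has bounded curvature and volume $O(1/k)$. Perelman's noncollapsing estimate then forces the entropy to tend to $-\infty$.

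The Ricci tensor is small where $1\ll R\ll\sqrt k$, so the metric is not Einstein. If it were a product, one factor would be a compact simply connected shrinker of dimension two or three. That factor would be a round sphere, by Hamilton and Ivey. Then $\operatorname{Ric}$ would have the eigenvalue $\frac12$ everywhere, which is again impossible.

The metric is not Kähler, since the generator of $H^2(S^2\times S^4)$ has square zero. Ricci solitons are real analytic and $M$ is simply connected, so local and global holonomy agree. Thus the metric is locally irreducible and nowhere locally Kähler. ∎
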